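\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{booktabs}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{leftmargin=*,itemsep=3pt}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\D}{\mathrm D}
\newcommand{\bd}{\mathbf d}

\title[Critical norm bounds for the NLS on $\mathbb T^d$]
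{Critical norm bounds and global existence for the NLS on $\mathbb T^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\raggedbottom
\begin{abstract}
We ask whether a solution of the nonlinear Schr\"odinger equation on a
rectangular torus can break down while its critical Sobolev norm stays
bounded. In every dimension, for either sign, and for every
mass-supercritical power satisfying the usual smoothness condition, we
show that such a breakdown produces a Euclidean solution with no larger
critical norm and with infinite scattering size in both time directions.
The periodic critical norm conjecture therefore holds whenever the
Euclidean one does. Known Euclidean theorems then give energy-supercritical
cases on tori, among them the cubic equation in all dimensions $d\ge5$,
and intercritical cases with nonpolynomial nonlinearity. The proof bounds
the number of distinct concentration bubbles and selects one by
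Poincar\'e recurrence. It needs neither a stability theory nor a minimal
counterexample.
\end{abstract}
\maketitle

\section{Introduction}

Let $d\ge1$ and $\T^d=\R^d/(L_1\Z\times\dots\times L_d\Z)$, with arbitrary
$L_j>0$. This paper concerns the equation
\begin{equation}\label{eq:nls}
 \ii\partial_tu+\Delta u=F(u):=\mu|u|^pu,
 \qquad u(0)=u_0\in H^s(\T^d),
\end{equation}
which is defocusing for $\mu=1$ and focusing for $\mu=-1$. The Euclidean
scaling preserves the norms of $\dot H^s$ and $L^q_{t,x}$, where
\[
 s=\frac d2-\frac2p,\qquad q=\frac{(d+2)p}{2}.
\]
We assume throughout that
\begin{equation}\label{eq:range}
 p>\frac4d,\qquad\text{and either $p$ is an even integer or $s<1+p$}.
\end{equation}
Thus $0<s<\frac d2$ and $q>p+2$. Unless $s=1$, no known conservation law
has the scaling of the critical norm. The \emph{critical norm conjecture}
asserts that a defocusing solution is global as long as this norm stays
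bounded. On $\R^d$ it also asserts that the $L^q_{t,x}$ norm is finite; see
\cite[Conjecture 1.3]{KVsuper}.

A \emph{Euclidean solution} on an interval $J$ is a function
$U\in C(J;\dot H^s(\R^d))$ that lies in $L^q(J'\times\R^d)$ for compact
$J'\subset J$ and satisfies Duhamel's formula. We say that $U$ \emph{blows
up in both directions} if $J$ is open and the $L^q_{t,x}$ norm of $U$ is
infinite near each of its endpoints, finite or not. Such a solution has
maximal lifespan. Define
\begin{equation}\label{eq:Ac}
 A_c=\inf\Bigl\{\sup_{t\in J}\|U(t)\|_{\dot H^s(\R^d)}:
 U\text{ blows up in both directions}\Bigr\},
\end{equation}
with $\inf\varnothing=\infty$. The Euclidean conjecture implies that
$A_c=\infty$ when $\mu=1$.

Our main result is that the same threshold governs the periodic problem.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:range} and let $\mu=\pm1$. Every $u_0\in H^s(\T^d)$
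generates a unique maximal solution $u\in C_tH^s\cap Y^s_{\mathrm{loc}}$
of \eqref{eq:nls}, on an interval $(T_-,T_+)$. If $T_+<\infty$, then
\begin{equation}\label{eq:main}
 \limsup_{t\uparrow T_+}\|P_{>K}u(t)\|_{\dot H^s(\T^d)}\ge A_c
 \qquad\text{for every dyadic }K\ge1,
\end{equation}
and likewise at $T_-$. Moreover, for $A<A_c$ and $A_0<\infty$ there is a
constant $C(A,A_0)$ such that
\begin{equation}\label{eq:uniform}
 \|u\|_{L^q(I\times\T^d)}+\|u\|_{Y^s(I)}\le C(A,A_0)
\end{equation}
whenever $I\subset(T_-,T_+)$ is compact, $|I|\le1$,
$\sup_{t\in I}\|u(t)\|_{\dot H^s}\le A$ and $\|u_0\|_{L^2}\le A_0$.
The space $Y^s$ is defined in Section~\ref{sec:estimates}.
\end{theorem}

In particular, the periodic conjecture holds for every pair $(d,p)$ in
\eqref{eq:range} for which the Euclidean conjecture holds. Some a priori
hypothesis is needed, since certain energy-supercritical defocusing
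equations blow up, both on $\R^d$ \cite{MRRS} and on $\T^{12}$
\cite{OpenAI}.

The critical local theory on tori began with Herr, Tataru, and
Tzvetkov~\cite{HTT}. It was extended to nonpolynomial nonlinearities by
Lee~\cite{Lee} and by Kwak and Kwon~\cite{KK}. For $s=1$, where the energy
supplies the a priori bound, large-data global existence is due to Ionescu
and Pausader~\cite{IP}, Yue~\cite{Yue}, and Kwak~\cite{Kwak}. At a
regularity that is not conserved, we know of two results, both with
$s=\frac12$. Yu and Yue~\cite{YY} treated the quintic equation on $\T^2$.
Song and Zhang~\cite{SoZ} treated the cubic equation on $\T^3$, and they
comment on higher even powers without carrying out the proof. To our
knowledge, no case with $s>1$, and no nonpolynomial case with $s\ne1$, had
been established. Table~\ref{tab:known} gives an overview.

\begin{table}[htbp]
\centering
\caption{The defocusing critical norm conjecture on tori. The entries for
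this paper refer to the ranges in Theorem~\ref{thm:euclidean}.}
\label{tab:known}
\small
\begin{tabular*}{\textwidth}{@{\extracolsep{\fill}}lll@{}}
\toprule
Regularity & Polynomial nonlinearity & Nonpolynomial nonlinearity\\
\midrule
$0<s<1$ & Yu--Yue~\cite{YY}, Song--Zhang~\cite{SoZ} & This paper\\
$s=1$ & Ionescu--Pausader~\cite{IP}, Yue~\cite{Yue} & Kwak~\cite{Kwak}\\
$s>1$ & This paper & This paper\\
\bottomrule
\end{tabular*}
\end{table}

On $\R^d$, the first case at a regularity that is not conserved was proved
by Kenig and Merle~\cite{KM}, and the first energy-supercritical cases by
Killip and Visan~\cite{KVsuper}. We quote the following results, none of
which assumes symmetry. The list is not exhaustive.

\begin{theorem}\label{thm:euclidean}
Let $\mu=1$, and suppose that one of the following holds:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $d=3$ and $\frac12\le s<1$ \cite{KM,Murphy1,Inter3};
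\item $d=4$, $\frac12\le s\le\frac32$ and $s\ne1$
 \cite{Murphy1,Murphy2,MMZ,DMMZ};
\item $d\ge5$, and either $s=\frac12$ \cite{Murphy2} or $p=2$
 \cite[Theorem 1.4]{KVsuper};
\item $d\ge5$ and $1<s<s_d$, where $s_5=s_6=\frac32$ and
 $s_d=\frac14\bigl(d+2-\sqrt{(d-2)^2-16}\bigr)$ for $d\ge7$
 \cite[Theorem 1.5]{KVsuper}.
\end{enumerate}
Then every maximal-lifespan Euclidean solution that is bounded in
$\dot H^s$ is global and belongs to $L^q(\R\times\R^d)$.
\end{theorem}

All these cases satisfy \eqref{eq:range}, so Theorem~\ref{thm:main} has the
following consequence.

\begin{corollary}\label{cor:defocusing}
In each case of Theorem~\ref{thm:euclidean}, and on every rectangular torus,
a maximal solution of \eqref{eq:nls} that is bounded in $H^s$ is global.
Its $L^q$ norm on each unit time interval is bounded by a function of
$\sup_t\|u(t)\|_{H^s}$.
\end{corollary}

Theorem~\ref{thm:main} does not prove any new Euclidean case. Where the
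Euclidean conjecture is open, it reduces the periodic one to it.

The proofs in \cite{IP,YY,SoZ} approximate a solution by a sum of nonlinear
profiles. This requires a stability theory, which is not available at the
required strength for small nonpolynomial powers. We work instead with weak
limits of the solutions themselves, as Kwak~\cite{Kwak} did for $s=1$. The
fact that the incoming state of such a limit can be read off from the
initial data is also taken from \cite{Kwak}; we prove it here for all $s$.
The use of spacetime Besov regularity of $F'(u)$ comes from \cite{KK}.
The reduction to shrinking time intervals and the extinction of linear
profiles come from \cite{IP}. For the quintic equation on $\T^3$, Chen and
Wang~\cite{CW} observed that on such intervals a qualitative Euclidean
theorem suffices, with no induction on the energy.

Our argument runs as follows. As in Bourgain's work~\cite{Bourgain99}, each
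subinterval carrying a fixed amount of $L^q$ norm contains a bubble. We
show that the bubbles fall into boundedly many classes, no matter how many
subintervals there are. A recurrence argument then selects a class that
reappears infinitely often in both time directions. The weak limit along
this class is the required Euclidean solution.

Section~\ref{sec:estimates} contains the nonlinear estimates, and
Section~\ref{sec:profiles} the local theory and the analysis of weak
limits. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

\paragraph{Notation.}
The multiplier $P_{\le N}$ has symbol $\psi(\xi/N)$, where $\psi$ is smooth
and radial, equals one for $|\xi|\le1$, and vanishes for $|\xi|\ge2$. Put
$P_{>N}=\operatorname{Id}-P_{\le N}$. On $\T^d$ we use
$P_1=P_{\le1}$, $P_N=P_{\le N}-P_{\le N/2}$ for dyadic $N\ge2$, and
$u_N=P_Nu$. On $\R^d$ we use $\dot P_N=P_{\le N}-P_{\le N/2}$ and
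$U_N=\dot P_NU$ for all $N\in2^\Z$. Functions on $\T^d$ are identified with
their periodic lifts. We write $\delta_yf=f(\cdot-y)-f$, and $\|\cdot\|_r$
denotes the \emph{spacetime} $L^r$ norm. Finally,
\[
 q_0=\frac{2(d+2)}d,\qquad
 \sigma(r)=\frac d2-\frac{d+2}r,\qquad
 \beta(r)=s-\sigma(r)=\frac{d+2}r-\frac2p,
\]
so that $\sigma(q_0)=0$ and $\sigma(q)=s$. Implicit constants may depend on
$d$, $p$ and the torus.

\section{Nonlinear estimates}\label{sec:estimates}

For a function $g$ from an interval $I$ to a Hilbert space, set
\[
 \|g\|_{V^2(I)}=\sup_{t\in I}\|g(t)\|
 +\sup_{t_0<\dots<t_k}\Bigl(\sum_j\|g(t_j)-g(t_{j-1})\|^2\Bigr)^{1/2}.
\]
If this norm is finite, then $g$ has one-sided limits, also at the ends of
$I$. Following \cite{HTT}, and summing over the dual lattice, define
\[
 \|u\|_{Y^\gamma(I)}^2=\sum_\xi\langle\xi\rangle^{2\gamma}
 \|\e^{\ii t|\xi|^2}\widehat u(t,\xi)\|_{V^2(I)}^2 .
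\]
Bounded Fourier multipliers, time restriction and extension by zero act
boundedly on $Y^\gamma$. The norm is square summable over disjoint
frequency sets and subadditive over adjacent compact intervals. Also,
$\|\e^{-\ii t\Delta}u\|_{V^2(L^2)}\lesssim\|u\|_{Y^0}$.

In this section, periodic functions $u,v,w$ are given on an interval $I$
with $|I|\le1$ and are extended by zero. We use three linear facts. First,
if the spatial spectrum of $u$ lies in a cube of side $K\ge1$, then
\begin{equation}\label{eq:str}
 \|u\|_r\lesssim K^{\sigma(r)}\|u\|_{Y^0},\qquad q_0<r\le\infty .
\end{equation}
For free solutions this is the Strichartz estimate of Killip and
Visan~\cite[Theorem 1.1]{KVtori}, building on \cite{Bourgain93,BD},
together with Galilean invariance. The general case follows from the
embedding of $V^2$ into the atomic space $U^r$, $r>2$ \cite{HHK}.

Second, for the same $u$ and all $h\in\R$,
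\begin{equation}\label{eq:mod}
 \|u-\e^{\ii h\Delta}u(\cdot-h)\|_r
 \lesssim(K^2|h|)^{1/r}K^{\sigma(r)}\|u\|_{Y^0},\qquad2\le r\le\infty .
\end{equation}
For $r=2$ this follows by integrating the definition of $V^2$ over the
partitions $t+h\Z$. For $r=\infty$ it is Bernstein's inequality, and the
other cases follow by interpolation.

Third, let $\cI f(t)=\int_{t_0}^t\e^{\ii(t-\tau)\Delta}f(\tau)\dd\tau$, with
$t_0\in I$ and $f\in L^1(I\times\T^d)$. By duality
\cite[Proposition 2.11]{HTT},
\begin{equation}\label{eq:dual}
 \|P_N\cI f\|_{Y^0(I)}\lesssim
 \sup_{\|v\|_{Y^0(I)}\le1}\Bigl|\iint f\,\overline{v_N}\Bigr| .
\end{equation}

On either $\T^d$ or $\R^d$, and for $q_0<m<q$, put
\[
 \|w\|_{(m)}=\sup_NN^{-2/p}\|w_N\|_\infty
 +\Bigl(\sum_NN^{m\beta(m)}\|w_N\|_m^m\Bigr)^{1/m}.
\]
On the torus, \eqref{eq:str} gives $\|w\|_{(m)}\lesssim\|w\|_{Y^s}$.

\begin{lemma}\label{lem:refined}
For $q_0<m<q$ and any set $\mathcal N$ of dyadic frequencies,
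\[
 \Bigl\|\sum_{N\in\mathcal N}|w_N|\Bigr\|_q\lesssim
 \Bigl(\sup_{N\in\mathcal N}N^{-2/p}\|w_N\|_\infty\Bigr)^{1-m/q}
 \|w\|_{(m)}^{m/q}.
\]
In particular, $\|w\|_q\lesssim\|w\|_{(m)}$.
\end{lemma}

\begin{proof}
We use Hedberg's pointwise argument. Let $\gamma$ be the supremum above,
$\beta=\beta(m)$, and $g^m=\sum_N(N^\beta|w_N|)^m$. Since
$\beta+\frac2p=\frac{d+2}m$,
\[
 \sum_{N\in\mathcal N}|w_N|\le\sum_N\min\{\gamma N^{2/p},gN^{-\beta}\}
 \lesssim\gamma^{1-m/q}g^{m/q}.
\]
Now take the $L^q$ norm.
\end{proof}

Let $G$ be either of the derivatives $F_z$, $F_{\bar z}$. It is homogeneous
of degree $p$ and smooth away from the origin, and it is a polynomial when
$p$ is even. For $0<\kappa\le\min\{1,p\}$,
\begin{equation}\label{eq:holder}
 |G(z)-G(z')|\lesssim|z-z'|^\kappa(|z|+|z'|)^{p-\kappa}.
\end{equation}
Given $0<\alpha<d$, write $r(\alpha)=\frac{d+2}{2+\alpha}>1$.

\begin{lemma}[Regularity of the potential]\label{lem:composition}
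There are $0<\alpha<1$, $\max\{s-1,0\}<\alpha_1<s$, $m_1\in(q_0,q)$ and
$0<\theta<p$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item On $\T^d$, put $r=r(\alpha)$ and
\[
 \|W\|_{\cB}=\|W\|_r+\sup_{(h,y)\ne0}
 \frac{\|W(\cdot-h,\cdot-y)-W\|_r}{(|h|^{1/2}+|y|)^\alpha}.
\]
Then $\|G(w)\|_{\cB}\lesssim\|w\|_{Y^s}^{p-\theta}\|w\|_q^\theta$.
\item On $\T^d$ for $N\ge2$, and on $\R^d$ for all $N$ and over any time
interval,
\[
 \|(G(w))_N\|_{r(\alpha_1)}\lesssim
 N^{-\alpha_1}\|w\|_{(m_1)}^{p-\theta}\|w\|_q^\theta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:refined}, each estimate persists when $\theta$ is
decreased. We may therefore choose $\theta$ separately in (a) and (b).

For (a), take $m<q$ so close to $q$ that $m>q_0$ and
$\beta=\beta(m)<\frac2m$. Let $\ell=|h|^{1/2}+|y|$. We compare both
$w_N(t-h,x-y)$ and $w_N(t,x)$ with $\e^{\ii h\Delta}w_N(t-h)$. The first
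difference is given by a multiplier of size $O(\ell N+\ell^2N^2)$, and the
second is covered by \eqref{eq:mod}. Together with \eqref{eq:str}, this gives
\[
 \|w_N(\cdot-h,\cdot-y)-w_N\|_m\lesssim
 \min\{1,(\ell N)^{2/m}\}N^{-\beta}\|w\|_{Y^s}.
\]
The sum over $N$ is $O(\ell^\beta\|w\|_{Y^s})$. Put
$\kappa=\frac12\min\{1,p\}$ and $\alpha=\kappa\beta$, so that
$\frac1r=\frac\kappa m+\frac{p-\kappa}q$. By \eqref{eq:holder} and H\"older's
inequality, the increment of $G(w)$ in $L^r$ is
$O(\ell^\alpha\|w\|_{Y^s}^\kappa\|w\|_q^{p-\kappa})$. Finally,
$\|G(w)\|_r\lesssim\|w\|_q^p$ because $I\times\T^d$ has bounded measure.

For (b), condition \eqref{eq:range} allows us to choose $m_1$ near $q_0$,
with $\beta_1=\beta(m_1)\notin\Z$, and a noninteger $\alpha_2$ such that
\[
 \max\{s-1,0\}<\alpha_2<
 \begin{cases}
  \beta_1,&p\text{ even},\\
  \min\{\beta_1,p,p\beta_1\},&\text{otherwise}.
 \end{cases}
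\]
We claim that
\begin{equation}\label{eq:alpha2}
 \|(G(w))_N\|_{r(\alpha_2)}\lesssim N^{-\alpha_2}\|w\|_{(m_1)}^p .
\end{equation}
Interpolating this with $\|G(w)\|_{(d+2)/2}\lesssim\|w\|_q^p$ proves (b) for
any $\alpha_1$ strictly between $\max\{s-1,0\}$ and $\alpha_2$.

By homogeneity, assume that $\|w\|_{(m_1)}=1$. Let $w_M^*$ be the spatial
convolution of $|w_M|$ with $M^d(1+M|x|)^{-d-1}$. Since $w_M$ is reproduced
by a Schwartz kernel at scale $M^{-1}$,
\begin{equation}\label{eq:star}
 |\nabla^jw_M(t,x-y)|\lesssim_jM^jw_M^*(t,x)\qquad(|y|\lesssim M^{-1}).
\end{equation}
Define $\lambda(t,x)\ge0$ by
$\lambda^{d+2}=\sum_M(M^{\beta_1}w_M^*)^{m_1}$. Young's inequality gives
$\|\lambda\|_{d+2}\lesssim1$ and $w_M^*\lesssim M^{2/p}$. If $\lambda(t,x)=0$,
then $w(t)=0$. Where $0<\lambda<\infty$, we have
\begin{equation}\label{eq:envelope}
 w_M^*\lesssim\lambda^{2/p}
 \min\{(M/\lambda)^{2/p},(\lambda/M)^{\beta_1}\}.
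\end{equation}
Let $w'=P_{\le N}w$ and $k=\lceil\alpha_2\rceil$. We show that, at each such
point and for $|y|\le N^{-1}$,
\begin{equation}\label{eq:pointwise}
 |G(w)-G(w')|+|\delta_y^kG(w')|\lesssim\lambda^2(\lambda/N)^{\alpha_2}.
\end{equation}
If $N\le\lambda$, this follows from $|w|\lesssim\lambda^{2/p}$ and
$\|w'\|_\infty\lesssim N^{2/p}$. Let $N>\lambda$. Then
$|w|+|w'|\lesssim\lambda^{2/p}$ and
$|w-w'|\lesssim\lambda^{2/p}(\lambda/N)^{\beta_1}$. Hence \eqref{eq:holder},
with $\kappa=\min\{1,p\}$, bounds the first term.

For the second term, freeze $\lambda=\lambda(t,x)$ and consider
$f(z)=\lambda^{-2/p}w'(t,x+z/\lambda)$ on the ball $|z|\le k\lambda/N$.
Summing \eqref{eq:star} and \eqref{eq:envelope} over $M\le N$ shows that
$f$ is bounded in $C^{\beta_1}$ on this ball. The ball is convex and has
radius at most $k$. By the chain rule in H\"older spaces and the choice of
$\alpha_2$, the function $G\circ f$ is bounded in $C^{\alpha_2}$ there. Its
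$k$th difference with step $\lambda y$ is therefore
$O((\lambda/N)^{\alpha_2})$. This proves \eqref{eq:pointwise}.

Now $\|\lambda^{2+\alpha_2}\|_{r(\alpha_2)}\lesssim1$. We apply the standard
bound $\|g_N\|_a\lesssim\sup_{|y|\le1/N}\|\delta_y^kg\|_a$ to $g=G(w')$, and
the boundedness of the projection to $G(w)-G(w')$. This gives
\eqref{eq:alpha2}.
\end{proof}

From now on $r=r(\alpha)$ and $\rho=2r'$, so that
$\sigma(\rho)=\frac\alpha2$. Fix a Schwartz function $\Phi$ on $\R^{1+d}$
with integral one and with Fourier support in the unit ball. Let $\Pi_K$ be
convolution with $K^{d+2}\Phi(K^2t,Kx)$. Put $W^{(1)}=\Pi_1W$, and
$W^{(K)}=\Pi_KW-\Pi_{K/2}W$ for dyadic $K\ge2$. Then $W=\sum_KW^{(K)}$ and
\[
 \|W^{(K)}\|_r\lesssim K^{-\alpha}\|W\|_{\cB}.
\]
The spacetime spectrum of $W^{(K)}$ lies in $\{|\tau|\le K^2,\ |\xi|\le K\}$.
The next proof adapts the cube and strip decomposition of \cite{HTT}; see
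also \cite{KK}.

\begin{lemma}\label{lem:bilinear}
There are $\delta>0$ and $C_0\ge16$ with the following property. Let
$\widetilde u$ be $u$ or $\overline u$, and suppose that
$K\le\max\{M,N\}/C_0$. Then $\iint W^{(K)}\widetilde u_M\overline{v_N}$
vanishes unless $M\sim N$, and in that case
\begin{equation}\label{eq:gain}
 \Bigl|\iint W^{(K)}\widetilde u_M\overline{v_N}\Bigr|\lesssim
 \bigl(K^{-\delta}+(K/N)^\delta\bigr)\|W\|_{\cB}\|u_M\|_{Y^0}\|v_N\|_{Y^0}.
\end{equation}
Consequently, for all $M$ and $N$,
\begin{equation}\label{eq:multiplier}
 \Bigl|\iint W\widetilde u_M\overline{v_N}\Bigr|\lesssim
 \min\Bigl\{\frac MN,\frac NM\Bigr\}^{\alpha/2}
 \|W\|_{\cB}\|u_M\|_{Y^0}\|v_N\|_{Y^0}.
\end{equation}
\end{lemma}

\begin{proof}
The vanishing follows from the spatial spectra. Partition frequency space
into cubes of side $K$. Each cube for $u_M$ interacts with $O(1)$ cubes for
$v_N$. By Cauchy--Schwarz, we may replace $u_M,v_N$ by functions $u,v$ whose
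spectra lie in single cubes at distance $\sim N$ from the origin.

Let $\Omega=K^{3/2}N^{1/2}$. Take a Schwartz function $\chi$ with integral
one and Fourier support in $[-1,1]$, and set
\[
 Qu(t)=\int\Omega\chi(\Omega h)\,\e^{\ii h\Delta}u(t-h)\dd h .
\]
The spectrum of $Qu$ lies in $\{|\tau+|\xi|^2|\le\Omega\}$. By
\eqref{eq:str}, \eqref{eq:mod} and Minkowski's inequality,
\[
 \|Qu\|_\rho\lesssim K^{\alpha/2}\|u\|_{Y^0},\qquad
 \|u-Qu\|_\rho\lesssim(K/N)^{1/(2\rho)}K^{\alpha/2}\|u\|_{Y^0}.
\]
By H\"older's inequality, we may thus replace $u,v$ by $Qu,Qv$.

If $\widetilde u=\overline u$, the product $\overline{Qu}\,\overline{Qv}$ has
time frequency of size $\sim N^2$. For large $C_0$ the integral then
vanishes. If $\widetilde u=u$, interacting frequencies satisfy
$\bigl||\xi|^2-|\xi'|^2\bigr|\lesssim\Omega$. Split both cubes into spherical
shells $S$ of thickness $\varpi=\max\{1,\Omega/N\}$. Each shell interacts
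with $O(1)$ others. On each cube, some coordinate has size $\gtrsim N$ and
constant sign. A shell therefore contains $O(\varpi K^{d-1})$ lattice points
of the cube, and
\[
 \|P_Su\|_\infty\lesssim(\varpi/K)^{1/2}K^{d/2}\|P_Su\|_{Y^0}.
\]
Interpolation with \eqref{eq:str} at an exponent in $(q_0,\rho)$ gives
$\|P_Su\|_\rho\lesssim(\varpi/K)^{\delta_1}K^{\alpha/2}\|P_Su\|_{Y^0}$ for
some $\delta_1>0$. The same bound holds for $QP_Su$. Since
$\varpi/K\le K^{-1}+(K/N)^{1/2}$, H\"older's inequality and summation over
the shells prove \eqref{eq:gain}.

For $K>\max\{M,N\}/C_0$, H\"older's inequality and \eqref{eq:str} give
\eqref{eq:gain} with the factor $(MN/K^2)^{\alpha/2}$ instead. Summing over
all $K$ proves \eqref{eq:multiplier}.
\end{proof}

\begin{proposition}\label{prop:nonlinear}
There is $\epsilon>0$ such that, for all $N\ge1$,
\begin{equation}\label{eq:nonlinear}
 N^s\Bigl|\iint F(u)\overline{v_N}\Bigr|\lesssim
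 \|u\|_{Y^s}^{p-\theta}\|u\|_q^\theta\|v\|_{Y^0}
 \sum_M\min\Bigl\{\frac MN,\frac NM\Bigr\}^{\epsilon}M^s\|u_M\|_{Y^0}.
\end{equation}
If $B\ge C_0$ is dyadic and $N\ge B^2$, then also
\begin{equation}\label{eq:weak}
 N^s\Bigl|\iint F(u)\overline{v_N}\Bigr|\lesssim\|u\|_{Y^s}^{p+1}
 \Bigl((B^{-\epsilon}+B^3|I|)\|v\|_{Y^0}
 +C_BN^{-\alpha/2}\|v_N\|_\rho\Bigr).
\end{equation}
Finally, if $u,u'$ have $Y^s$ norms at most $R$ and $L^q$ norms at most
$\eta$, then
\begin{equation}\label{eq:difference}
 \|\cI(F(u)-F(u'))\|_{Y^0}\lesssim R^{p-\theta}\eta^\theta\|u-u'\|_{Y^0}.
\end{equation}
\end{proposition}

\begin{proof}
Write $c_M=M^s\|u_M\|_{Y^0}$ and $E=\|u\|_{Y^s}^{p-\theta}\|u\|_q^\theta$.
For $N=1$, estimate \eqref{eq:nonlinear} follows from
\[
 \|F(u)\|_1\le\|u\|_q^p\|u\|_{(d+2)/d}\lesssim E\|u\|_{m_1}
 \lesssim E\sum_MM^{-\beta(m_1)}c_M .
\]
Let $N\ge2$. Choose an even, real Schwartz kernel $k_N(y)=N^dk(Ny)$ with
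mean zero that reproduces $v_N$. Then
\begin{equation}\label{eq:expand}
 \iint F(u)\overline{v_N}=\int k_N(y)\sum_M\iint
 \bigl(W_y\,\delta_yu_M+W'_y\,\overline{\delta_yu_M}\bigr)
 \overline{v_N}\dd y,
\end{equation}
where $W_y=\int_0^1F_z(u+\vartheta\delta_yu)\dd\vartheta$, and $W_y'$ is
defined in the same way from $F_{\bar z}$. Lemma~\ref{lem:composition}
applies to both potentials, uniformly in $y$. Moreover,
\[
 \int|k_N(y)|\,\|\delta_yu_M\|_{Y^0}\dd y\lesssim\min\{1,M/N\}M^{-s}c_M .
\]

For $M\ge N/16$, estimate \eqref{eq:multiplier} bounds the $M$th term of
\eqref{eq:expand} by $EM^{-s}c_M\|v\|_{Y^0}$. For $M<N/16$, only spatial
frequencies $\sim N$ of the potentials contribute. Choose exponents $a,a_*$
with
\[
 \max\{s-1,0\}<\sigma(a)<\alpha_1,\qquad\sigma(a)+\sigma(a_*)=\alpha_1 .
\]
Then $q_0<a,a_*<\infty$ and
$\frac1a+\frac1{a_*}+\frac1{r(\alpha_1)}=1$. By
Lemma~\ref{lem:composition}(b) and \eqref{eq:str}, the $M$th term is at most
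a constant times
\[
 EN^{-\alpha_1}\frac MN\,M^{\sigma(a)-s}c_MN^{\sigma(a_*)}\|v\|_{Y^0}
 =EN^{-s}\Bigl(\frac MN\Bigr)^{1+\sigma(a)-s}c_M\|v\|_{Y^0}.
\]
The last exponent is positive, so \eqref{eq:nonlinear} follows.

For \eqref{eq:weak}, the terms with $M\notin[N/B,BN]$ carry a factor
$B^{-\epsilon}$ by the bounds just proved. In the other terms, decompose
each potential as $\sum_KW^{(K)}$. For $K\le N/B$ only $M\sim N$ contributes.
The range $K\le B$ is bounded using
$\|\Pi_BW\|_\infty\lesssim B^{2+\alpha}\|W\|_r$ and the $L^\infty_tL^2_x$
norms of the other two factors. This gives the term $B^3|I|$. The range
$B<K\le N/B$ carries a factor $B^{-\delta}$ by \eqref{eq:gain}. For $K>N/B$,
H\"older's inequality in $L^r\times L^\rho\times L^\rho$ gives the last term
of \eqref{eq:weak}. We decrease $\epsilon$ so that $\epsilon\le\delta$.

Finally, $F(u)-F(u')=W(u-u')+W'\overline{(u-u')}$, with potentials of
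$\cB$ norm $O(R^{p-\theta}\eta^\theta)$. Thus \eqref{eq:difference} follows
from \eqref{eq:dual}, \eqref{eq:multiplier} and Schur's test.
\end{proof}

\section{Periodic concentration analysis}\label{sec:profiles}

A \emph{solution} of \eqref{eq:nls} on $I$ is a function $u\in C(I;H^s)$
that satisfies Duhamel's formula and lies in $Y^s(I')$ for each compact
$I'\subset I$. The sign of $\mu$ plays no role in what follows.

\subsection{Local theory}

Local well-posedness is known from \cite{HTT,Lee,KK}. We derive the
statements we need from Proposition~\ref{prop:nonlinear}. By Bernstein's
inequality,
\begin{equation}\label{eq:low}
 \|P_{\le N}u\|_{L^q(I\times\T^d)}\lesssim
 (N^2|I|)^{1/q}\|u\|_{L^\infty_tH^s}.
\end{equation}

\begin{proposition}\label{prop:local}
Each $u_0\in H^s$ generates a unique maximal solution, and its $L^2$ norm is
conserved. In addition:
\begin{enumerate}[label=\textup{(\roman*)}]
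\item For each $A>0$ there is $\eta(A)>0$ with the following property. If
$u$ is a solution on a compact interval $I$ with $|I|\le1$,
$\|u\|_{L^\infty_tH^s}\le A$ and $\|u\|_q\le\eta(A)$, then
$\|u\|_{Y^s(I)}\lesssim A$.
\item If $T_+<\infty$ and $u$ is bounded in $H^s$ near $T_+$, then the
$L^q$ norm of $u$ is infinite near $T_+$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose weights $1\le\omega_N\uparrow\infty$ with
$\omega_{2N}\le2^{\epsilon/2}\omega_N$ and
$\sum_N\omega_N^2N^{2s}\|P_Nu_0\|_{L^2}^2<\infty$. Consider the functions in
$C(I;L^2)$ with $\sum_N\omega_N^2N^{2s}\|u_N\|_{Y^0(I)}^2\le R^2$. They form
a complete space in the $Y^0(I)$ metric. By \eqref{eq:low} and
Lemma~\ref{lem:refined}, they satisfy
\[
 \|u\|_q\lesssim R\inf_N\bigl((N^2|I|)^{1/q}+\omega_N^{-1}\bigr),
\]
which tends to zero with $|I|$. Take $R$ large and then $I$ short. By
\eqref{eq:dual}, \eqref{eq:nonlinear} and Schur's test, the Duhamel map
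preserves this space. By \eqref{eq:difference}, it is a contraction. The
fixed point lies in $C(I;H^s)$ by dominated convergence in $\xi$.
Uniqueness follows from \eqref{eq:difference} on short subintervals. To
prove conservation of mass, differentiate $\|P_{\le N}u\|_{L^2}^2$ and let
$N\to\infty$, using $u\in L^{p+2}_{t,x}$.

For (i), put $X(T)=\|u\|_{Y^s([\min I,T])}$. The Fourier coefficients of $u$
are absolutely continuous in time, so $X$ is continuous. It satisfies
$X\lesssim A+\eta^\theta X^{p+1-\theta}$, and a continuity argument gives (i).

If (ii) failed, then (i) would bound the $Y^s$ norm on some interval
$[t,T_+)$. The solution would then converge in $H^s$ at $T_+$ and could be
continued.
\end{proof}

We extend a solution on a compact interval $I$, $|I|\le1$, to all of $\R$ by
the free evolution. This does not change its $Y^s$ norm. Let
$b=\frac q{p+1}>1$, and suppose that $\|u\|_{Y^s(I)}\le\Lambda$. Then
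$\|F(u)\|_{L^b(I\times\T^d)}\lesssim\Lambda^{p+1}$ and
$\|P_{\le N}u\|_\infty\lesssim\Lambda N^{2/p}$. Since
$\frac{d+2}b-2=\frac2p$, the equation and Bernstein's inequality give
\begin{equation}\label{eq:equi}
 |P_{\le N}u(t,x)-P_{\le N}u(t',x')|\lesssim_\Lambda
 N^{2/p}\bigl(N|x-x'|+(N^2|t-t'|)^{1-1/b}\bigr)
\end{equation}
whenever $N^2|t-t'|\le1$.

\subsection{Frames and linear waves}

For triples $\cO=(N,t,x)$ and $\cO'=(N',t',x')$ in
$2^{\mathbb N}\times\R\times\T^d$, put
\[
 \D(\cO,\cO')=\Bigl|\log\frac N{N'}\Bigr|+NN'|t-t'|
 +(NN')^{1/2}\operatorname{dist}(x,x').
\]
A \emph{frame} is a sequence $\cO_n=(N_n,t_n,x_n)$ with $N_n\to\infty$.
Boundedness of $\D(\cO_n,\cO_n')$ is an equivalence relation on frames.

Let $\cS_0$ consist of the functions $\varphi$ with
$\widehat\varphi\in C_c^\infty(\R^d\setminus\{0\})$. Let $\varphi_{\cO}$ be
the periodization of $N^{d-2/p}\varphi(N(\cdot-x))$. For periodic $f$,
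\begin{equation}\label{eq:pairing}
 \bigl\langle N^{-2/p}f(x+\cdot/N),\varphi\bigr\rangle_{\R^d}
 =\langle f,\varphi_{\cO}\rangle_{\T^d}.
\end{equation}
We have $\|\varphi_{\cO}\|_{L^1}\lesssim_\varphi N^{-2/p}$ and
$\|\varphi_{\cO}\|_{L^2}\lesssim_\varphi N^s$. Along a frame, convergence of
Riemann sums gives
\begin{equation}\label{eq:riemann}
 \|\varphi_{\cO_n}\|_{\dot H^{-s}(\T^d)}\to\|\varphi\|_{\dot H^{-s}(\R^d)}.
\end{equation}

\begin{lemma}\label{lem:linear}
If $f$ has spectrum in $\{|\xi|\le2N\}$ and $0<|t|\le1$, then
\begin{equation}\label{eq:extinction}
 \|\e^{\ii t\Delta}f\|_{L^\infty}\lesssim
 N^d\bigl((N^2|t|)^{-1/2}+|t|^{1/2}\bigr)\|f\|_{L^1}.
\end{equation}
If two frames satisfy $\D(\cO_n,\cO_n')\to\infty$ and $t_n-t_n'\to0$, then
for $\varphi,\varphi'\in\cS_0$,
\begin{equation}\label{eq:orthogonal}
 \bigl\langle\e^{-\ii t_n\Delta}\varphi_{\cO_n},
 \e^{-\ii t_n'\Delta}\varphi'_{\cO_n'}\bigr\rangle_{\dot H^{-s}(\T^d)}\to0 .
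\end{equation}
\end{lemma}

\begin{proof}
The function $\e^{\ii t\Delta}f$ is the convolution of $f$ with a product of
$d$ smooth Weyl sums of length $O(N)$. We bound all but one of them by
$O(N)$. The last has the form
$S=\sum_k\chi(k/N)\e^{2\pi\ii(ky+k^2\tau)}$, with $\chi\in C_c^\infty$ and
$|\tau|\sim|t|$. Squaring and summing by parts in $k$, we obtain
\[
 |S|^2\lesssim\sum_{|h|\lesssim N}
 \frac N{(1+N\operatorname{dist}(2h\tau,\Z))^2}
 \lesssim N(1+N|\tau|)\Bigl(1+\frac1{N|\tau|}\Bigr)
 \lesssim N^2|t|+\frac1{|t|}.
\]
This proves \eqref{eq:extinction}.

It suffices to prove \eqref{eq:orthogonal} along subsequences. If the scales
separate, the spectra are eventually disjoint. Otherwise
$N_n\sim N_n'$. If $N_n^2|t_n-t_n'|\to\infty$, then \eqref{eq:extinction}
bounds the pairing by $o(N_n^{-2s}N_n^dN_n^{-4/p})=o(1)$. In the remaining
case, the functions $\e^{\ii N_n^2(t_n'-t_n)\Delta}\varphi$ are bounded in the
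Schwartz class, while $N_n\operatorname{dist}(x_n,x_n')\to\infty$. The pairing
then tends to zero by spatial decay.
\end{proof}

\subsection{Euclidean limits and their incoming states}

\begin{lemma}[Euclidean limits]\label{lem:limit}
Let $u_n$ be solutions on $I_n=[a_n,b_n]$, extended by the free evolution,
with $|I_n|\to0$ and $\|u_n\|_{Y^s(I_n)}\le\Lambda$. Let $\cO_n$ be a frame
with $t_n\in I_n$, and set
\[
 U_n(t,x)=N_n^{-2/p}u_n(t_n+N_n^{-2}t,\,x_n+N_n^{-1}x).
\]
Along a subsequence, the endpoints of $J_n=N_n^2(I_n-t_n)$ converge in
$[-\infty,\infty]$ to those of a closed interval $J$. Moreover, there is
$U\in C(\R;\dot H^s)\cap L^q(J\times\R^d)$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $P_{\le M}U_n\to P_{\le M}U$ locally uniformly, for each $M\in2^\Z$.
For every $K\ge1$,
\[
 \sup_t\|U(t)\|_{\dot H^s}\le
 \limsup_{n\to\infty}\|P_{>K}u_n\|_{L^\infty(I_n;\dot H^s)}.
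\]
\item $(\ii\partial_t+\Delta)U=\mathbf1_JF(U)$ in the Duhamel sense.
\item $\sum_MM^{2s}\|\e^{-\ii t\Delta}U_M\|_{V^2(\R;L^2)}^2\lesssim\Lambda^2$.
In particular, the incoming state
$\phi=\lim_{t\to-\infty}\e^{-\ii t\Delta}U(t)$ exists in $\dot H^s$.
\item For every $\varphi\in\cS_0$,
\[
 \bigl\langle u_n(a_n),\e^{\ii(a_n-t_n)\Delta}\varphi_{\cO_n}\bigr\rangle
 \to\langle\phi,\varphi\rangle .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $U_n$ solve the equation with nonlinearity
$\mathbf1_{J_n}F(U_n)$, and their period cells exhaust $\R^d$. By scaling and
Sobolev embedding, they are bounded on one cell in
$L^\infty_tL^{dp/2}_x$ and in $L^q(J_n;L^q_x)$. On that cell we also have
$\|P_{>M}U_n(t)\|_{L^2}\lesssim\Lambda M^{-s}$.

By \eqref{eq:equi} and the Arzel\`a--Ascoli theorem, each $P_{\le M}U_n$
converges locally uniformly along a common subsequence. Hence $U_n$
converges in $C_{\mathrm{loc}}(\R;L^2_{\mathrm{loc}})$ to some $U$, and we
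may assume that it converges almost everywhere. Fatou's lemma gives
$U(t)\in L^{dp/2}(\R^d)$ and $U\in L^q(J\times\R^d)$. The uniform local
bounds show that $U_n(t)\to U(t)$ as tempered distributions. This identifies
the limits of $P_{\le M}U_n$.

For $\varphi\in\cS_0$ and large $n$, the function $\varphi_{\cO_n}$ has no
frequencies below $2K$. Therefore \eqref{eq:pairing} and \eqref{eq:riemann}
give the norm bound in (a). No polynomial is lost in this duality, because
$U(t)\in L^{dp/2}$.

The functions $\mathbf1_{J_n}F(U_n)$ converge almost everywhere to
$\mathbf1_JF(U)$. They are bounded in $L^b$ on $\R\times B$, uniformly over
unit balls $B$, and $b>1$. Thus Duhamel's formula, tested against a Schwartz
function, passes to the limit. This is (b).

For a fixed $M$ and a fixed finite partition, each increment of
$\e^{-\ii t\Delta}U_M$ is a distributional limit of rescaled increments of
$\e^{-\ii t\Delta}P_{MN_n}u_n$. Lower semicontinuity of the $L^2$ norm and
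Fatou's lemma in $M$ give (c). Each $\e^{-\ii t\Delta}U_M$ is weakly
continuous and has strong one-sided limits, so it is strongly continuous.
Summing in $M$ gives $U\in C(\R;\dot H^s)$.

For (d), set $v_n(t)=\e^{\ii(t-t_n)\Delta}\varphi_{\cO_n}$ and
$g_n(t)=\langle u_n(t),v_n(t)\rangle$. By \eqref{eq:pairing},
\[
 \lim_{R\to\infty}\lim_{n\to\infty}g_n(t_n-RN_n^{-2})
 =\lim_{R\to\infty}\langle\e^{\ii R\Delta}U(-R),\varphi\rangle
 =\langle\phi,\varphi\rangle .
\]
Let $I_n'=I_n\cap(-\infty,t_n-RN_n^{-2}]$, which may be empty. Then
\[
 |g_n(t_n-RN_n^{-2})-g_n(a_n)|
 =\Bigl|\int_{I_n'}\int_{\T^d}F(u_n)\overline{v_n}\Bigr| .
\]
The function $v_n$ is a sum of $O_\varphi(1)$ pieces $P_Nv_n$ with
$N\sim_\varphi N_n$, and $\|v_n\|_{Y^0}\lesssim_\varphi N_n^s$. By
\eqref{eq:extinction},
\[
 \|P_Nv_n\|_{L^\infty(I_n'\times\T^d)}\lesssim_\varphi
 N_n^{s+d/2}(R^{-1/2}+|I_n|^{1/2}).
\]
Interpolating with \eqref{eq:str} at an exponent in $(q_0,\rho)$, we find
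$\delta_2>0$ such that
\[
 \|P_Nv_n\|_{L^\rho(I_n'\times\T^d)}\lesssim_\varphi
 N_n^{s+\alpha/2}(R^{-1}+|I_n|)^{\delta_2}.
\]
We now apply \eqref{eq:weak} on $I_n'$. Since $|I_n|\to0$,
\[
 \limsup_{n\to\infty}|g_n(t_n-RN_n^{-2})-g_n(a_n)|
 \lesssim_{\Lambda,\varphi}B^{-\epsilon}+C_BR^{-\delta_2}.
\]
Letting $R\to\infty$ and then $B\to\infty$ proves (d).
\end{proof}

By (c) and the embedding of $V^2$ into $U^a$, $a>2$, the function
$|\nabla|^sU$ belongs to all nonendpoint Strichartz spaces. So $U$ is also a
solution on $J$ under the definitions that require such bounds, as in
\cite{KM}.

\begin{lemma}\label{lem:small}
There is $\eta_0>0$, independent of $\Lambda$, with the following property.
If $U$ is as in Lemma~\ref{lem:limit} and $\|\phi\|_{\dot H^s}\le\eta_0$, then
$\sup_t\|U(t)\|_{\dot H^s}\lesssim\|\phi\|_{\dot H^s}$, with a constant
independent of $\Lambda$.
\end{lemma}

\begin{proof}
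Take all norms over $(-\infty,T]\times\R^d$, and set
\[
 c_M=M^s\bigl(\|U_M\|_{L^\infty_tL^2_x}+\|U_M\|_{q_0}\bigr),\qquad
 X(T)=\Bigl(\sum_Mc_M^2\Bigr)^{1/2}.
\]
By (c) and the Euclidean Strichartz estimate, $X(\infty)<\infty$. By
dominated convergence, $X$ is continuous and
$\lim_{T\to-\infty}X(T)\lesssim\|\phi\|_{\dot H^s}$. Bernstein's inequality
and interpolation give $\|U_M\|_a\lesssim M^{\sigma(a)-s}c_M$ for
$q_0\le a\le\infty$. Hence $\|U\|_q\lesssim\|U\|_{(m_1)}\lesssim X$.

Expand $\dot P_NF(U)$ by finite differences, as in \eqref{eq:expand}. For
$M\ge N/16$, place the potential in $L^{(d+2)/2}$ and $\delta_yU_M$ in
$L^{q_0}$. For $M<N/16$, apply Lemma~\ref{lem:composition}(b) and place
$\delta_yU_M$ in $L^a$, where $\sigma(a)=\alpha_1$. We obtain
\[
 N^s\|\dot P_NF(U)\|_{q_0'}\lesssim X^p\sum_M
 \min\bigl\{(N/M)^s,(M/N)^{1+\alpha_1-s}\bigr\}c_M .
\]
The Euclidean Strichartz estimates and Schur's test now give
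$X\lesssim\|\phi\|_{\dot H^s}+X^{p+1}$. A continuity argument finishes the
proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

In the next two subsections we fix $A<\infty$ and solutions $u_n$ on compact
intervals $I_n$ such that
\begin{equation}\label{eq:bad}
 |I_n|\to0,\qquad\|u_n\|_{L^\infty(I_n;H^s)}\le A,\qquad
 \|u_n\|_{L^q(I_n\times\T^d)}\to\infty .
\end{equation}
Let $\eta=\eta(A)$ be as in Proposition~\ref{prop:local}. Choose consecutive
compact subintervals $I_n^1,\dots,I_n^{k_n}$ of $I_n$, on each of which the
$L^q$ norm of $u_n$ equals $\eta$, with $k_n\to\infty$. Then
$\|u_n\|_{Y^s(I_n^i)}\lesssim A$.

\subsection{Counting bubbles}

\begin{lemma}\label{lem:bubble}
There is $c=c(A)>0$ such that, for all large $n$ and all $1\le i\le k_n$,
some triple $\cO_n^i=(N,t_0,x_0)$ with $t_0\in I_n^i$ satisfies
$N^2|I_n^i|\ge c$ and
\begin{equation}\label{eq:bubble}
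 |P_Nu_n(t,x)|\ge cN^{2/p}
 \quad\text{for }t\in I_n^i,\ |t-t_0|\le cN^{-2},\ |x-x_0|\le cN^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:low}, there is a dyadic $N_0\sim_A|I_n^i|^{-1/2}$ for which
$P_{\le N_0}u_n$ has $L^q$ norm at most $\frac\eta2$ on $I_n^i$. Apply
Lemma~\ref{lem:refined} to the frequencies above $N_0$. It gives $N>N_0$ and
a point of $I_n^i\times\T^d$ at which $|P_Nu_n|\gtrsim_AN^{2/p}$. By
\eqref{eq:equi}, this bound persists on the stated neighborhood.
\end{proof}

The scales of these triples tend to infinity, uniformly in $i$. For
$1\le l\le k_n$, define an array $\bd_{n,l}$ in the compact metrizable space
$\mathcal X=[0,\infty]^{\Z\times\Z}$ by
\[
 \bd_{n,l}(i,j)=\D(\cO_n^{l+i},\cO_n^{l+j}),
\]
with value $0$ when an index is out of range. Call $\bd\in\mathcal X$ a
\emph{limit array} if it is the limit of $\bd_{n,l_n}$ along a subsequence
on which $l_n\to\infty$ and $k_n-l_n\to\infty$. For a limit array, the
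condition $\bd(i,j)<\infty$ defines an equivalence relation on $\Z$.

\begin{lemma}\label{lem:count}
There is $\ell_0=\ell_0(A)$ such that every limit array has at most $\ell_0$
equivalence classes.
\end{lemma}

\begin{proof}
Let $i_1,\dots,i_\ell\in[-L,L]$ be pairwise inequivalent. Work along the
subsequence that defines the array, and restrict $u_n$ to
$[a_n,b_n]=\bigcup_{|i|\le L}I_n^{l_n+i}$. Its $Y^s$ norm there is
$O(LA+A)$. We apply Lemma~\ref{lem:limit} to each of the frames
$\cO_n^{l_n+i_j}$, which we now denote by
$\cO_{n,j}=(N_{n,j},t_{n,j},x_{n,j})$. This gives limits $U^j$ with incoming
states $\phi^j$.

By \eqref{eq:bubble} and Lemma~\ref{lem:limit}(a),
$|\dot P_1U^j(0,0)|\ge c$. Hence $\|U^j(0)\|_{\dot H^s}\gtrsim c$.
Lemma~\ref{lem:small} gives $\|\phi^j\|_{\dot H^s}\ge c_1$, where $c_1>0$
depends on $A$ but not on $L$.

For any $\varphi^1,\dots,\varphi^\ell\in\cS_0$, Lemma~\ref{lem:limit}(d),
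\eqref{eq:riemann} and \eqref{eq:orthogonal} yield
\begin{align*}
 \Bigl|\sum_j\langle\phi^j,\varphi^j\rangle\Bigr|
 &=\lim_{n\to\infty}\Bigl|\Bigl\langle u_n(a_n),
 \sum_j\e^{\ii(a_n-t_{n,j})\Delta}\varphi^j_{\cO_{n,j}}\Bigr\rangle\Bigr|\\
 &\le A\Bigl(\sum_j\|\varphi^j\|_{\dot H^{-s}}^2\Bigr)^{1/2}.
\end{align*}
By duality, $\sum_j\|\phi^j\|_{\dot H^s}^2\le A^2$. Thus
$\ell\le A^2/c_1^2$.
\end{proof}

\subsection{Recurrence on short intervals}

Lemma~\ref{lem:count} shows that some class is infinite. To obtain a
solution that blows up in both directions, we need a class that is unbounded
on both sides. We arrange this by choosing the central index $l_n$ at
random.

\begin{proposition}\label{prop:extract}
Assume \eqref{eq:bad}. There is a Euclidean solution $U$ that blows up in
both directions and satisfies, for every $K\ge1$,
\begin{equation}\label{eq:inherit}
 \sup_t\|U(t)\|_{\dot H^s}\le
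 \limsup_{n\to\infty}\|P_{>K}u_n\|_{L^\infty(I_n;\dot H^s)}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\nu_n$ be the distribution of $\bd_{n,l}$ when the integer $l$ is
uniformly distributed in $[\sqrt{k_n},k_n-\sqrt{k_n}]$. Let $\nu$ be a weak
subsequential limit of these probability measures on $\mathcal X$. The shift
$(\mathsf S\bd)(i,j)=\bd(i+1,j+1)$ is a homeomorphism, and
$\mathsf S\bd_{n,l}=\bd_{n,l+1}$. Hence $\nu$ is shift invariant. Every
neighborhood of a point of $\operatorname{supp}\nu$ has positive $\nu_n$
measure for all large $n$ in the subsequence. Every point of
$\operatorname{supp}\nu$ is therefore a limit array.

Consider the Borel sets
\[
 \mathcal E_i=\{\bd:\bd(i,j)=\infty\text{ for all }j<i\},\qquad i\in\Z .
\]
A limit array lies in $\mathcal E_i$ exactly when $i$ is the least element of
its class. By Lemma~\ref{lem:count},
$\sum_i\mathbf1_{\mathcal E_i}\le\ell_0$ on $\operatorname{supp}\nu$, so
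$\sum_i\nu(\mathcal E_i)\le\ell_0$. By invariance, all the $\mathcal E_i$ have
the same measure. They are therefore null sets. The same argument applies to
greatest elements. Consequently, there is a limit array in which the class
$\mathcal C$ of $0$ is unbounded both above and below.

Pass to a subsequence that defines this array, and relabel so that $l_n$
becomes the index $0$. Write $\cO_n^i=(N_n^i,t_n^i,x_n^i)$, and rescale $u_n$
by the frame $\cO_n^0$. By a diagonal argument, we may assume that
\[
 (N_n^0)^2(\min I_n^i-t_n^0)\to\tau_i\qquad(i\in\Z).
\]
Every $i$ lies strictly between two elements of $\mathcal C$, so each
$\tau_i$ is finite. For $i\in\mathcal C$ we may also assume that
$N_n^i/N_n^0$ is eventually a constant $M_i$, and that the rescaled centers
of $\cO_n^i$ converge. Here we use the lift of $x_n^i$ nearest to $x_n^0$.
Lemma~\ref{lem:bubble} gives $\tau_{i+1}-\tau_i\ge cM_i^{-2}$ for
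$i\in\mathcal C$. Thus $J=\bigcup_i[\tau_i,\tau_{i+1}]$ is an open interval.

For each $L$, apply Lemma~\ref{lem:limit} on $\bigcup_{|i|\le L}I_n^i$ with
the frame $\cO_n^0$, and pass to a diagonal subsequence. On
$(\tau_{-L},\tau_{L+1})$, the limits for $L$ and for all larger values come
from the same functions, so they agree. They define a Euclidean solution $U$
on $J$ that satisfies \eqref{eq:inherit}.

Let $i\in\mathcal C$. By \eqref{eq:bubble} and local uniform convergence,
$|\dot P_{M_i}U|\ge cM_i^{2/p}$ on a subset of
$[\tau_i,\tau_{i+1}]\times\R^d$ of measure $\gtrsim c^{d+1}M_i^{-d-2}$. Since
$\frac{2q}p=d+2$ and $\dot P_{M_i}$ is uniformly bounded on $L^q$,
\[
 \int_{\tau_i}^{\tau_{i+1}}\int_{\R^d}|U|^q\dd x\dd t\gtrsim c^{q+d+1}
 \qquad(i\in\mathcal C).
\]
As $\mathcal C$ is unbounded in both directions, the $L^q$ norm of $U$ is
infinite near both endpoints of $J$.
\end{proof}

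\subsection{Global existence and uniform bounds}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:main}]
Existence and uniqueness are contained in Proposition~\ref{prop:local}.
Suppose that $T_+<\infty$ and that \eqref{eq:main} fails for some $K$. The
upper limit in \eqref{eq:main} is then finite. By conservation of mass, $u$
is bounded in $H^s$ near $T_+$. Proposition~\ref{prop:local}(ii) provides
compact intervals $I_n\subset[T_+-\frac1n,T_+)$ on which the $L^q$ norm of
$u$ is at least $n$. Proposition~\ref{prop:extract}, with $u_n=u$, gives a
Euclidean solution that blows up in both directions and has
$\sup_t\|U(t)\|_{\dot H^s}<A_c$. This contradicts \eqref{eq:Ac}. Time
reversal gives the statement at $T_-$.

Now fix $A<A_c$ and $A_0$. We claim that there are $\tau_0>0$ and
$B_0<\infty$ such that every solution obeying the hypotheses of
\eqref{eq:uniform} has $L^q$ norm at most $B_0$ on each subinterval of length
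at most $\tau_0$. Otherwise we obtain a sequence as in \eqref{eq:bad}, with
$\dot H^s$ norms at most $A$. Proposition~\ref{prop:extract} again
contradicts \eqref{eq:Ac}. An interval of length at most one therefore
splits into boundedly many pieces to which Proposition~\ref{prop:local}(i)
applies. Adding the resulting bounds proves \eqref{eq:uniform}.
\end{proof}

\begin{remark}
Theorem~\ref{thm:main} also has content for the focusing sign. For $s=1$ and
$d\ge5$, Killip and Visan~\cite{KVfocus} proved that a Euclidean solution has
finite $L^q$ norm if the supremum of its $\dot H^1$ norm is less than the
$\dot H^1$ norm of the ground state. The ground state is itself stationary,
so $A_c$ equals its $\dot H^1$ norm. By \eqref{eq:main}, any finite-time
blowup on $\T^d$ must carry at least the kinetic energy of the ground state
to arbitrarily high frequencies, whatever its mass and energy.
\end{remark}

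\end{document}
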